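\documentclass[11pt]{report}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fM}{\mathfrak M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{The Infinite-Volume Dynamics of the\\ Charge-Symmetric Quantum Coulomb Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\chapter*{Summary}

By the theorem of Dyson and Lenard, the energy of a system of charged fermions is bounded below by a multiple of the particle number. Lieb and Lebowitz deduced from this energetic stability that the free energy has a thermodynamic limit. The corresponding statement about the time evolution has been missing. In an infinite system, fast particles and the long-range force could both carry a disturbance in from spatial infinity in finite time.

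We show that this does not happen in the three-dimensional gas of positive and negative fermions of equal mass, at any positive temperature and any common chemical potential. The particles are point charges, and the Coulomb potential is cut off neither at short nor at long distances. Whenever the finite-volume Gibbs states converge, so do all of their real-time correlation functions. The limits are given by an automorphism group of the von Neumann algebra of the limit state, and that state satisfies the KMS condition. The proof carries over to infinite systems the method by which Kieffer obtained global solutions of the Maxwell--Pauli equations from the stability of matter.

\chapter{Introduction}

A piece of bulk matter behaves as though its walls were absent. Its pressure does not depend on the shape of the container, and neither should the outcome of an experiment of finite duration performed deep inside it. The first of these facts is a theorem. It rests on the \emph{stability of matter of the second kind} \cite{DL67} and on screening \cite{LL72}. The second is a statement about dynamics. For quantum spin systems it follows from the finite speed of propagation \cite{LR72}. Non-relativistic particles have no maximal speed, and the Coulomb force acts instantaneously at all distances.

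Kieffer \cite{Kie20} asked whether \emph{energetic stability} implies \emph{dynamic stability}. For finitely many electrons coupled to their own electromagnetic field, he showed that a lower bound on the energy yields weak solutions for all time. The dependence of that bound on the particle number plays no role in his work. Here we study the dynamical counterpart of stability of the second kind, that is, the existence of a time evolution for infinitely many charges at positive density.

\section{The Coulomb Gas}

We use units in which $\hbar$, the elementary charge and twice the particle mass equal one. Let $\Omega\subset\R^3$ be bounded and open. The one-particle space is $L^2(\Omega;\C^4)$, the components being labelled by the charge $e=\pm1$ and the spin. On the fermionic Fock space $\mathcal F_\Omega$ over it we consider
\begin{equation}
H=T+W-\mu N,\qquad T=\sum_i(-\Delta_i),\qquad W=\sum_{i<j}\frac{e_ie_j}{|x_i-x_j|},
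\end{equation}
with Dirichlet boundary conditions. Here $N$ is the particle number and $\mu\in\R$. By Hardy's inequality, $H$ is self-adjoint on the domain of $T$ in each $N$-particle sector. For $0<\beta<\infty$ the Gibbs state and the Heisenberg evolution are
\[
\rho=\frac{e^{-\beta H}}{\Tr e^{-\beta H}},\qquad \omega_\Omega(X)=\Tr\rho X,\qquad \tau^\Omega_t(X)=e^{itH}Xe^{-itH}.
\]
We omit the label $\Omega$ when the domain is fixed.

For an open set $O\subset\Omega$, let $\fF(O)$ be the von Neumann algebra generated by the annihilation operators $a(f)$, $f\in L^2(O;\C^4)$. It is canonically isomorphic to $\mathcal B(\mathcal F_O)$, and so does not depend on $\Omega$. Write $B(y,R)$ for an open ball and $B_R=B(0,R)$. The elements of $\bigcup_R\fF(B_R)$ are called \textbf{local}, and the norm closure of this union is denoted by $\fF$.

\section{Motivation and Main Result}

The traditional approach to the dynamics of a continuous quantum gas is to extract convergent subsequences of the time-dependent Green's functions, and to reconstruct a unitary group from the limits \cite[\S6.3]{BR97}. Its known defect, recalled for instance in \cite{DLL25}, is that the observables at time $t$ need not lie in the algebra generated by the observables at time zero. The limit then contains degrees of freedom which have arrived from infinity, and the equilibrium state need not determine it. Our main result excludes this for the Coulomb gas.

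\begin{thm}[Infinite-Volume Dynamics]\label{thm:main}
Fix $\beta>0$ and $\mu\in\R$. Let $\Omega_n\subset\R^3$ be bounded open sets such that every ball is contained in all but finitely many of them.
\begin{enumerate}
\item A subsequence of the states $\omega_{\Omega_n}$ converges in norm on every $\fF(B_R)$.
\item Suppose that $\omega_{\Omega_n}(X)\to\omega_\infty(X)$ for all local $X$. Let $(\pi,\mathcal H,\Psi)$ be the GNS representation of the state $\omega_\infty$ of $\fF$, and let $\fM=\pi(\fF)''$. Then there is a $\sigma$-weakly continuous group $(\sigma_t)_{t\in\R}$ of $*$-automorphisms of $\fM$ such that
\begin{equation}\label{eq:green}
\lim_{n\to\infty}\omega_{\Omega_n}\big(\tau^{\Omega_n}_{t_1}(X_1)\cdots\tau^{\Omega_n}_{t_k}(X_k)\big)
=\big\langle\Psi,\sigma_{t_1}(\pi(X_1))\cdots\sigma_{t_k}(\pi(X_k))\Psi\big\rangle
\end{equation}
for all $k$, all real $t_1,\dots,t_k$ and all local $X_1,\dots,X_k$. The state of $\fM$ defined by $\Psi$ is faithful, and it is a $\beta$-KMS state for $\sigma$.
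\end{enumerate}
\end{thm}

There is no assumption of low density, high temperature or uniqueness of the phase, and no further subsequence is taken in \eqref{eq:green}. Earlier constructions in the continuum require a short-range potential together with an ultraviolet cutoff, a low density or one space dimension. They are reviewed in Chapter~\ref{ch:other}. We know of no previous result of this kind for point charges with Coulomb forces.

We do assume that the two kinds of particle have the same mass and chemical potential, as in a non-relativistic electron--positron plasma. This symmetry is needed for Lemma~\ref{lem:FP}. The theorem does not cover electrons and heavy nuclei.

\section{Proof Strategy and the $\eps$-Modified System}

The argument of \cite{Kie20}, which builds on \cite{GNS95}, has three steps. The Schr\"odinger flow is made tractable by a dissipative term, and a second term is added to restore the normalization. Stability of matter, with room to spare, gives bounds that do not depend on the approximation. Compactness then gives a limit. We use the same three steps, with every estimate made local in space.

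We first state the uniform bounds. For a function $f$ on $\R^3$ put
\[
N(f)=\sum_if(x_i),\quad Q(f)=\sum_ie_if(x_i),\quad N_y=N(\one_{B(y,1)}),\quad \Phi(x)=\sum_i\frac{e_i}{|x-x_i|}.
\]
For a function $F$ of the configuration put $\|F\|_{\omega,k}=\omega(|F|^k)^{1/k}$. Let $\psi_\alpha$ be an orthonormal eigenbasis of $H$, with particle numbers $N_\alpha$, energies $E_\alpha$ and Gibbs weights $p_\alpha$. For $\xi=(\alpha,x_2,\dots,x_{N_\alpha})$, charge and spin labels included, define
\[
u_\xi(x)=(p_\alpha N_\alpha)^{1/2}\psi_\alpha(x,x_2,\dots,x_{N_\alpha})\in\C^4,
\]
extended by zero outside $\Omega$. Then $\int|u_\xi\rangle\langle u_\xi|\,d\xi$ is the one-particle density matrix. Under an integral in $\xi$, functions of the configuration such as $N_y$ and $\Phi$ are evaluated on the particles $2,\dots,N_\alpha$.

\begin{thm}[Uniform Local Bounds]\label{thm:bounds}
The following hold for all $k\ge1$, with constants independent of $\Omega$ and $y\in\R^3$. First,
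\begin{equation}\label{eq:N}
\|N_y\|_{\omega,k}+\big\|\,\|\Phi\|_{L^2(B(y,1))}\big\|_{\omega,k}\lesssim_k1 .
\end{equation}
Second, for $\ell\ge1$ and real $f\in C_c^\infty(B(y,\ell))$,
\begin{equation}\label{eq:Q}
\|Q(f)\|_{\omega,k}\lesssim_k\ell^{3/2}\|\nabla f\|_\infty .
\end{equation}
Third, if $B(y,2)\subset\Omega$, $0\le s<5/2$ and $\zeta\in C_c^\infty(B_2;[0,1])$, then
\begin{equation}\label{eq:Hs}
\int(1+N_y)^k\|\zeta(\cdot-y)u_\xi\|_{H^s}^2\,d\xi\lesssim_{k,s,\zeta}1 .
\end{equation}
\end{thm}

To follow an observable in $B_R$, we divide space into overlapping cells of size $\eps=R^{-3/5}$. This embeds $\mathcal F_\Omega$ in a larger Fock space by an isometry $\cJ$. We delete from the Hamiltonian the passage of fast particles between cells and the core of the Coulomb potential. Duhamel's formula alone does not control the resulting error. We therefore add a damping which dominates the deleted terms, after which the error is bounded by the \emph{expectation} of the damping in the Gibbs state.

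Kieffer restores the norm by a nonlinear scalar term, which would couple all regions of space. We restore it by local Lindblad terms. The result is a semigroup $\cT_t$ of unital completely positive maps, the \textbf{$\eps$-modified system}, constructed in \S\ref{sec:construction}. It depends on a second large parameter $\Lambda$, which governs the treatment of the long-range force. We measure its accuracy in the $\tau_t$-invariant norm
\[
\|X\|_\rho=\Tr|\rho^{1/2}X\rho^{1/2}|=\sup_{\|b\|\le1}|\langle\rho^{1/2},X\rho^{1/2}b\rangle_{\HS}|\le\|X\| .
\]

\begin{thm}[Accuracy and Locality of the $\eps$-Modified System]\label{thm:eps}
There is a $\Lambda_*$, and for each $\Lambda\ge\Lambda_*$ an $R_0(\Lambda)$, with the following property. Let $R\ge R_0(\Lambda)$, $\Omega\supset B_{4\Lambda^2R}$, $0\le t\le1$, and $X\in\fF(B_R)$ with $\|X\|\le1$. Then the contraction $X^\eps(t)=\cJ^*\cT_t(X\otimes1)\cJ$ satisfies
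\begin{align}
\|\tau_t(X)-X^\eps(t)\|_\rho&\lesssim t\Lambda^{-1/2}+\Lambda^{-100},\label{eq:accuracy}\\
\dist\big(X^\eps(t),\fF(B_{2\Lambda^2R})\big)&\lesssim t^2\Lambda^{20}+\Lambda^{-100},\label{eq:locality}
\end{align}
where the distance is taken in operator norm.
\end{thm}

These errors do not tend to zero as $R\to\infty$, because the Coulomb interaction is scale invariant. However, a suitable choice of $\Lambda$ makes them $o(t)$, uniformly in large $R$. Many short time steps then give the next result, from which Theorem~\ref{thm:main} follows by compactness.

\begin{thm}[Quasi-Locality, Uniformly in the Volume]\label{thm:local}
For all $R,\delta>0$ and $t\in\R$ there is an $R'>R$ with the following property. If $\Omega\supset B_{R'}$ and $X$ is in the unit ball of $\fF(B_R)$, then some $X'$ in the unit ball of $\fF(B_{R'})$ satisfies $\|\tau_t(X)-X'\|_\rho\le\delta$.
\end{thm}

Chapter~\ref{ch:prelim} collects the known results that we use. Theorem~\ref{thm:bounds} is proved in Chapter~\ref{ch:stability}. Chapter~\ref{ch:other} describes related work. Chapter~\ref{ch:eps} contains the proofs of Theorems~\ref{thm:eps}, \ref{thm:local} and \ref{thm:main}, and Chapter~\ref{ch:open} lists some remaining questions.

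\chapter{Mathematical Preliminaries}\label{ch:prelim}

\section{Notation and Definitions}

Constants, written $C$ or implicit in $\lesssim$, may depend on $\beta$, $\mu$, fixed cutoff profiles and displayed subscripts. They never depend on $\Omega$, $R$ or $\Lambda$. We write $p=-i\nabla$, $\dG$ for second quantization, and $\Xi(A)=\Tr e^{-\beta A}$. The function $\log\Xi$ is convex.

Fix a radial $g\in C_c^\infty(B_1)$ with $g\ge0$ and $\int_0^\infty(g*g)(s)\,ds=1$, and let $g_{r,y}(x)=g((x-y)/r)$. A change of variables gives a smooth version of the decomposition of \cite{FdlL86}:
\begin{equation}\label{eq:FdlL}
\frac1{|x-x'|}=\int_0^\infty\frac{dr}{r^5}\int_{\R^3}g_{r,y}(x)g_{r,y}(x')\,dy .
\end{equation}
Let $G_a(x-x')$ be the contribution of $r<a$. Then $0\le G_a(x)\le|x|^{-1}\one(|x|<2a)$, and $|x|^{-1}-G_a$ is smooth. In particular $G_1\in H^s$ for $s<1/2$.

\section{Fundamental Results}

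\begin{lem}[Stability of Matter]\label{lem:stab}
For $\delta>0$ we have $\delta T+W\ge-C\delta^{-1}N$. Consequently, if a state $\omega$ has one-particle density matrix $\gamma$ and $\chi\in C_c^\infty(\R^3;[0,1])$, then
\[
\omega\Big(\sum_{i<j}\chi(x_i)^2\chi(x_j)^2\frac{e_ie_j}{|x_i-x_j|}\Big)\ge-\delta\Tr(-\Delta\,\chi\gamma\chi)-C\delta^{-1}\Tr(\chi\gamma\chi).
\]
If $\chi$ is supported in a ball of radius $2$, then also $(\Tr\chi\gamma\chi)^{5/3}\lesssim\Tr(-\Delta\,\chi\gamma\chi)$.
\end{lem}

The case $\delta=1$ is the theorem of Dyson and Lenard \cite{DL67,LS10}, and the general case follows by scaling. The second inequality is the first one applied to the localized state, whose $k$-particle density matrices are $\chi^{\otimes k}\gamma^{(k)}\chi^{\otimes k}$ \cite[Appendix A]{HLS09}. The third follows from the Lieb--Thirring kinetic energy inequality \cite{LS10}. The lemma shows that, for fixed $\Omega$, the partition functions below are finite, as are the expectations of $N^k(1+T)$.

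We use three standard facts about Sobolev spaces on $\R^3$. The first is Kato's inequality $|x|^{-1}\le\frac\pi2|p|$. The second is the product rule
\begin{equation}\label{eq:product}
\|ff'\|_{H^{s+s'-3/2}}\lesssim_{s,s'}\|f\|_{H^s}\|f'\|_{H^{s'}},\qquad0<s,s'<3/2 .
\end{equation}
The third concerns the Dirichlet eigenpairs $(\phi_k,\lambda_k)$ of a ball. For $f$ supported in a fixed compact subset of the ball and $s\in\R$, the sum $\sum_k\lambda_k^s|\langle\phi_k,f\rangle|^2$ is comparable to $\|f\|^2_{H^s}$. This follows from elliptic regularity for even $s\ge0$, and then by interpolation and duality.

The compactness argument uses the Ocneanu ultraproduct. See \cite[\S3 and Theorem 4.1]{AH14} for the following statement.

\begin{lem}[Ultraproducts]\label{lem:ultra}
Let $\omega_n$ be faithful normal states of von Neumann algebras $\fM_n$, and let $\mathcal U$ be a free ultrafilter on $\mathbb N$. Let $\mathcal I$ be the set of bounded sequences $x_n\in\fM_n$ with $\lim_{\mathcal U}\omega_n(x_n^*x_n+x_nx_n^*)=0$. Let $\mathcal N$ be the set of bounded sequences $x$ with $x\mathcal I+\mathcal Ix\subset\mathcal I$. Then $\widetilde\fM=\mathcal N/\mathcal I$ is a von Neumann algebra, and $\widetilde\omega=\lim_{\mathcal U}\omega_n$ is a faithful normal state of it. The modular group of $\widetilde\omega$ acts on sequences termwise, by the modular groups of the $\omega_n$.
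\end{lem}

Finally, by Takesaki's theorem \cite[Theorem 5.3.10]{BR97}, a faithful normal state is $\beta$-KMS for exactly one $\sigma$-weakly continuous automorphism group, namely its modular group with time rescaled.

\chapter{Stability of Matter and Uniform Bounds}\label{ch:stability}

In this chapter we allow a bounded real external potential $U$ which acts equally on both charges. We write $H_U=H+N(U)$ and denote its Gibbs state by $\omega_U$. The function $u_\xi$ is then built from $\omega_U$. Put
\[
m(a)=\sup\{\omega_U(N_y):y\in\R^3,\ \|U\|_\infty\le a\}.
\]
This is finite for each $\Omega$, since by convexity $\beta\omega_U(N)\le\log\Xi(H-(a+1)N)-\log\Xi(H+aN)$. The main task is to bound it independently of $\Omega$.

\section{Charge Fluctuations}

We begin with an inequality of Fr\"ohlich and Park \cite{FP78}, and include its proof in our setting.

\begin{lem}[Gaussian Domination]\label{lem:FP}
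For real $f\in C_c^\infty(\R^3)$ we have $\Xi(H_U+Q(f))\le e^{\beta\|\nabla f\|_2^2/8\pi}\,\Xi(H_U)$.
\end{lem}

\begin{proof}
Let $G$ be the convolution of $|x|^{-1}$ with a centered Gaussian probability density. Let $G(\cdot,\cdot)$ be the associated positive bilinear form on real measures, and let $h=-\Delta f/4\pi$. Replace $|x|^{-1}$ by $G$ and $f$ by $G*h$. With $\nu=\sum_ie_i\delta_{x_i}$, the sum $W+Q(f)$ becomes
\[
\tfrac12G(\nu+h,\nu+h)-\tfrac12G(0)N-\tfrac12G(h,h).
\]
Restrict the trace to at most $k$ particles of each sign. By the Feynman--Kac formula it equals
\[
e^{\beta G(h,h)/2}\iint\exp\Big(-\frac12\int_0^\beta G(\nu_s^+-\nu_s^-+h,\nu_s^+-\nu_s^-+h)\,ds\Big)\,dP(\nu^+)\,dP(\nu^-).
\]
Here $\nu_s^\pm$ is the counting measure at time $s$ of a family of Brownian bridges in $\Omega$. The finite real signed measure $P$ contains the permutation signs, the spin sums and the one-body terms. By charge symmetry, the same $P$ occurs twice.

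Let $\varphi$ be the centered Gaussian process with covariance $\int_0^\beta G(\cdot,\cdot)\,ds$. The double integral equals
\[
\mathbb E\Big[e^{i\varphi(h)}\Big|\int e^{i\varphi(\nu)}dP(\nu)\Big|^2\Big],
\]
and so it is at most its value for $h=0$. Moreover $G(h,h)\le\|\nabla f\|_2^2/4\pi$. Now let the Gaussian density shrink to a point. Then $G-|x|^{-1}\to0$ in $L^2$ and $G*h\to f$ uniformly, so the restricted traces converge. Finally let $k\to\infty$.
\end{proof}

Since $Q(f)$ does not commute with $H$, a bound on partition functions is not yet a bound on its distribution. The next lemma closes this gap.

\begin{lem}[Exponential Moments]\label{lem:exp}
Let $f\in C_c^\infty(\R^3)$ be real, and let $F$ be $Q(f)$ or $N(f)$. Then $\Tr(e^Fe^{-\beta H_U})\le\Xi(A)$, where $A=H_U-F/\beta-N(|\nabla f|^2)$.
\end{lem}

\begin{proof}
Fix the particle number, and let $\psi(s)=e^{sF/\beta}e^{-sH_U}\psi$. The identity
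$\re\langle e^{2V}\phi,-\Delta\phi\rangle=\|\nabla(e^V\phi)\|^2-\|(\nabla V)e^V\phi\|^2$, with $V=sF/\beta$, gives
\[
\frac d{ds}\|\psi(s)\|^2\le-2\langle\psi(s),A\psi(s)\rangle,\qquad0<s\le\beta .
\]
The same computation applies on the $k$-th exterior power of the $N$-particle space. It shows that the product of the $k$ largest singular values of $e^Fe^{-\beta H_U}$ is at most the corresponding product for $e^{-\beta A}$. Weak logarithmic majorization implies the inequality between the sums of singular values. Now sum over $N$.
\end{proof}

We record two consequences. For $\phi\ge0$, convexity gives
\begin{equation}\label{eq:PB}
\log\Xi(H_U-N(\phi))-\log\Xi(H_U)\le\beta\,\omega_{U-\phi}(N(\phi)).
\end{equation}
Let $\|U\|_\infty\le a$ and $0<\lambda\le1$. Apply Lemma~\ref{lem:exp} to $N(f)$, where $f$ is $c\lambda$ times a nonnegative cutoff which equals one on $B(y,1)$ and is supported in $B(y,2)$. For a small constant $c$ we have $f/\beta+|\nabla f|^2\le\lambda$. So \eqref{eq:PB} yields $\log\omega_U(e^{c\lambda N_y})\lesssim\lambda\,m(a+\lambda)$, and hence
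\begin{equation}\label{eq:Nmom}
\|N_y\|_{\omega_U,k}\lesssim_km(a+\lambda)+\lambda^{-1}.
\end{equation}

For $F=Q(f)$, convexity gives $\Xi(A)^2\le\Xi(H_U-2Q(f)/\beta)\,\Xi(H_U-2N(|\nabla f|^2))$. By Lemma~\ref{lem:FP} and \eqref{eq:PB},
\begin{equation}\label{eq:Qexp}
\log\omega_U(e^{\pm Q(f)})\le\frac{\|\nabla f\|_2^2}{4\pi\beta}+\beta\,\omega_{U-2|\nabla f|^2}\big(N(|\nabla f|^2)\big).
\end{equation}
Replacing $f$ by $sf$, averaging over the two signs and letting $s\to0$, we obtain
\begin{equation}\label{eq:Qvar}
\omega_U(Q(f)^2)\lesssim\|\nabla f\|_2^2+\omega_U\big(N(|\nabla f|^2)\big).
\end{equation}
This passage from Gaussian domination to a variance is familiar from \cite{DLS78}.

\section{Bound on the Density}

The next lemma is the energy--entropy balance inequality \cite[Theorem 5.3.15]{BR97} for an annihilation operator.

\begin{lem}[Energy--Entropy Balance]\label{lem:EEB}
Let $\zeta\in C_c^\infty(B(y,2);[0,1])$. Let $\phi_k$ be an orthonormal basis of Dirichlet eigenfunctions in $L^2(\Omega\cap B(y,2);\C^4)$, with eigenvalues $\lambda_k$. Put
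\[
F_\xi=2\nabla\zeta\cdot\nabla u_\xi+(\Delta\zeta)u_\xi+\zeta(U-\mu+e\Phi)u_\xi .
\]
Then, for every $k$,
\begin{equation}\label{eq:EEB}
\frac{\lambda_k}2\int|\langle\phi_k,\zeta u_\xi\rangle|^2d\xi+\re\int\langle\zeta u_\xi,\phi_k\rangle\langle\phi_k,F_\xi\rangle\,d\xi\le\beta^{-1}e^{-\beta\lambda_k/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $f=\zeta\phi_k\in H_0^1(\Omega)$, $A=a(f)$, and $n=\omega_U(A^*A)=\int|\langle f,u_\xi\rangle|^2d\xi$. Since $\beta(E_\alpha-E_{\alpha'})=\log(p_{\alpha'}/p_\alpha)$ and $\omega_U(AA^*)\le1$, Jensen's inequality gives
\[
\beta\sum_{\alpha,\alpha'}p_\alpha|\langle\psi_{\alpha'},A\psi_\alpha\rangle|^2(E_\alpha-E_{\alpha'})\le n\log\frac1n\le\frac{\beta\lambda_k}2n+e^{-\beta\lambda_k/2}.
\]
Test the eigenvalue equation for $\psi_\alpha$ with $f\otimes A\psi_\alpha$. This shows that the sum on the left equals
\[
\int\langle u_\xi,f\rangle\langle f,(-\Delta+U-\mu+e\Phi)u_\xi\rangle\,d\xi ,
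\]
with the Laplacian understood as a form. The second factor is $\lambda_k\langle\phi_k,\zeta u_\xi\rangle+\langle\phi_k,F_\xi\rangle$.
\end{proof}

\begin{lem}[Local Density and Kinetic Energy]\label{lem:density}
We have $m(1)\lesssim1$. For $U=0$ and all $y$, we have $\int\|\nabla u_\xi\|^2_{L^2(B(y,1))}d\xi\lesssim1$.
\end{lem}

\begin{proof}
Let $\|U\|_\infty\le a$, $0<\lambda\le1$ and $a+\lambda\le2$. Put
\[
n_*=m(a+\lambda)+\lambda^{-1},\qquad\kappa=\sup_y\int\|\nabla u_\xi\|^2_{L^2(B(y,1))}d\xi<\infty .
\]
Take $\zeta=\chi^2$, where $\chi\in C_c^\infty(B(y,2);[0,1])$ equals one on $B(y,1)$, and sum \eqref{eq:EEB} over $k$. The sum of the right sides is bounded, since the $\lambda_k$ dominate the eigenvalues of the ball. We have $\re\langle\zeta u,2\nabla\zeta\cdot\nabla u+(\Delta\zeta)u\rangle=-\|u\nabla\zeta\|_2^2$. Writing $\zeta_i=\zeta(x_i)$ and $\zeta_i^2+\zeta_j^2=2\zeta_i\zeta_j+(\zeta_i-\zeta_j)^2$, we get
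\begin{equation}\label{eq:sum}
\frac12\int\|\nabla(\zeta u_\xi)\|_2^2\,d\xi+2\omega_U\Big(\sum_{i<j}\frac{\zeta_i\zeta_je_ie_j}{|x_i-x_j|}\Big)+\omega_U(\mathcal R)\le Cn_*,
\end{equation}
where $\mathcal R=\sum_{i<j}(\zeta_i-\zeta_j)^2e_ie_j|x_i-x_j|^{-1}$. By Lemma~\ref{lem:stab}, the middle term is at least $-C\delta\kappa-C_\delta n_*$.

To estimate $\mathcal R$ we insert \eqref{eq:FdlL}, and split the integral at $r_1=n_*^{-1/2}\le1$ and at $1$. The part $r<r_1$ is bounded by $Cr_1N(\one_{B(y,4)})^2$. By \eqref{eq:Nmom}, its expectation is $O(r_1n_*^2)$. For the remaining parts we use, with $f=g_{r,x}$ and any constant $c$, the identity
\[
\sum_{i<j}(\zeta_i-\zeta_j)^2e_ie_jf(x_i)f(x_j)=Q\big((\zeta-c)^2f\big)Q(f)-Q\big((\zeta-c)f\big)^2 .
\]
Only $x\in B(y,r+2)$ contributes.

For $r_1<r\le1$ take $c=\zeta(x)$, so that $|\nabla((\zeta-c)^lf)|\lesssim r^{l-1}$ for $l=0,1,2$. By \eqref{eq:Qvar} and the Cauchy--Schwarz inequality, the expectation is bounded in absolute value by $C(r^3+\omega_U(N(\one_{B(x,r)})))$. Its integral over $x$ is $O(r^3n_*)$, so this range contributes $O(n_*/r_1)$.

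For $r>1$ take $c=0$. Then \eqref{eq:Qvar} gives $\omega_U(Q(f)^2)\lesssim rn_*$ and $\omega_U(Q(\zeta^lf)^2)\lesssim n_*$ for $l=1,2$. This range contributes at most $Cn_*\int_1^\infty r^{-3/2}dr$.

Altogether $|\omega_U(\mathcal R)|\lesssim n_*^{3/2}$. Take the supremum over $y$ in \eqref{eq:sum} and choose $\delta$ small. This gives $\kappa\lesssim n_*^{3/2}$. The last inequality of Lemma~\ref{lem:stab} now shows that $m(a)^{5/3}\lesssim n_*^{3/2}$. By Young's inequality,
\[
m(a)\le\tfrac14\big(m(a+\lambda)+\lambda^{-1}\big)+C .
\]
Apply this with $a=2-2^{-l}$ and $\lambda=2^{-l-1}$ for $l=0,1,\dots$. Since $m(2)<\infty$, we obtain $m(1)\le\sum_l4^{-l}(2^{l-1}+C)\lesssim1$. The bound on $\kappa$ for $U=0$ follows on taking $a=0$ and $\lambda=1$.
\end{proof}

\section{Moments and Regularity}

\begin{proof}[Proof of Theorem \ref{thm:bounds}]
The bound on $N_y$ is \eqref{eq:Nmom} with $a=0$ and $\lambda=1$. For \eqref{eq:Q}, normalize $f$ by $\ell^{3/2}\|\nabla f\|_\infty=1/2$. The right side of \eqref{eq:Qexp} with $U=0$ is then at most $C(1+m(1))$.

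Next put
\[
\Upsilon=1+N(\one_{B(y,4)})+\int_1^\infty\frac{dr}{r^5}\int_{B(y,r+2)}|Q(g_{r,x})|\,dx .
\]
Since $\|Q(g_{r,x})\|_{\omega,k}\lesssim_kr^{1/2}$ for $r\ge1$, all moments of $\Upsilon$ are bounded. In the rest of the proof, $\zeta$ denotes an arbitrary cutoff in $C_c^\infty(B(y,2);[0,1])$. Splitting \eqref{eq:FdlL} at $r=1$ shows that
\begin{equation}\label{eq:Phi}
\|\zeta\Phi\|_{H^s}\lesssim_{s,\zeta}\Upsilon,\qquad s<1/2 .
\end{equation}
This completes the proof of \eqref{eq:N}.

Adding one particle changes $\Upsilon$ by a bounded amount. Therefore
\[
\int\Upsilon^k\|\zeta u_\xi\|_2^2\,d\xi\lesssim_k\omega(\Upsilon^{k+1})\lesssim_k1 .
\]
Call $s>0$ \emph{good} if $\int\|\zeta u_\xi\|^2_{H^s}d\xi\lesssim_\zeta1$ for all $\zeta$. If $s$ is good, interpolation and H\"older's inequality give
\begin{equation}\label{eq:weighted}
\int\Upsilon^k\|\zeta u_\xi\|^2_{H^{s'}}d\xi\lesssim_{k,s',\zeta}1,\qquad0\le s'<s .
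\end{equation}
Now let $B(y,2)\subset\Omega$. By \eqref{eq:EEB} and the Cauchy--Schwarz inequality,
\[
\lambda_k^2\int|\langle\phi_k,\zeta u_\xi\rangle|^2d\xi\le4\int|\langle\phi_k,F_\xi\rangle|^2d\xi+4\beta^{-1}\lambda_ke^{-\beta\lambda_k/2}.
\]
Multiplying by $\lambda_k^{s-2}$ and summing, we see that $s$ is good as soon as $\int\|F_\xi\|_{H^{s-2}}^2d\xi\lesssim_\zeta1$ for all $\zeta$.

Write $\zeta\Phi u_\xi=(\zeta\Phi)(\zeta'u_\xi)$ with a larger cutoff $\zeta'$. By Lemma~\ref{lem:density}, $s=1$ is good. Then \eqref{eq:product}, \eqref{eq:Phi} and \eqref{eq:weighted} control $F_\xi$ in every Sobolev space of negative order, so every $s<2$ is good. Repeating the step with $s'$ close to $3/2$ controls $F_\xi$ in every order below $1/2$. So every $s<5/2$ is good, and \eqref{eq:weighted} gives \eqref{eq:Hs}.
\end{proof}

Because $H^2\subset L^\infty$, \eqref{eq:Hs} also controls close pairs. If $B(y,2)\subset\Omega$ and $\phi\ge0$, then
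\begin{equation}\label{eq:pairs}
\omega\Big(N_y^k\sum_{i\ne j:\ x_i,x_j\in B(y,1)}\phi(x_i-x_j)\Big)\lesssim_k\|\phi\|_{L^1(B_2)} .
\end{equation}

\chapter{Other Models}\label{ch:other}

\section{Continuous Systems}

Ruelle \cite{Rue71} obtained the thermodynamic limit of the Green's functions of dilute gases with short-range forces. Park \cite{Par85} obtained subsequential limits for superstable Bose gases. For fermions whose interaction is regularized in the ultraviolet, the dynamics exists on the CAR algebra. This was shown by Narnhofer and Thirring \cite{NT90}, and by means of Lieb--Robinson bounds in \cite{GNRS20,HLS23}.

Without such a regularization one cannot expect norm continuity in time \cite{Sie26}. For bounded continuous potentials, Siebert \cite{Sie24} constructed an extension of the CAR algebra which is invariant under the dynamics in Fock space. He reduced the KMS property of limit Gibbs states to a convergence statement of the type \eqref{eq:green}, which he left as a hypothesis. Recently Lemm, Lu and Singh \cite{LLS26} proved a Lieb--Robinson bound for continuum fermions in one dimension, in states with controlled moments of the local particle number and energy. The works on Coulomb systems that we have cited \cite{LL72,FP78,HLS09} concern equilibrium quantities.

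\section{Lattice Systems}

The closest analogue of Theorem~\ref{thm:main} is due to Deuchert, Lampart and Lemm \cite{DLL25}, who proved the KMS property of limit Gibbs states of lattice bosons. They truncate unbounded local terms with the help of moment bounds, following \cite{KVS24}, and we do the same for the particle number and the charge fluctuations. Lieb--Robinson bounds for Lindblad evolutions appear in \cite{Pou10}. Adding interactions one length scale at a time, as in Lemma~\ref{lem:LR} below, is an idea from the study of power-law spin systems \cite{CL19,KS20}. We prove the version that we need.

\chapter{The $\eps$-Modified System}\label{ch:eps}

Throughout this chapter $\Lambda$ is large, $R$ is large depending on $\Lambda$, and
\begin{equation}\label{eq:param}
L=\Lambda^2R,\quad\eps=R^{-3/5},\quad K=R^{24/25},\quad M=K/\eps=R^{39/25},\quad n_0=R^{1/100}.
\end{equation}
We assume that $\Omega\supset B_{4L}$. The number $K$ is a momentum cutoff, $1/M$ is the radius of the Coulomb core, and $n_0$ is a cutoff on the local particle number. An auxiliary number $K'>M$, chosen in Lemma~\ref{lem:error}, serves only to keep the damping bounded. No constant depends on $K'$. We write $o(1)$ for a quantity which tends to zero as $R\to\infty$ with $\Lambda$ fixed, uniformly in $\Omega$.

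\section{The Construction}\label{sec:construction}

\subsection*{Cells}

Choose a real $\chi\in C_c^\infty(B_1)$ with $\sum_{z\in\mathbb Z^3}\chi(\cdot-z)^2=1$. The set of \textbf{sites} is $I=\{z\in\eps\mathbb Z^3:B(z,\eps)\cap\Omega\ne\emptyset\}$, and we put $\chi_z=\chi((\cdot-z)/\eps)$. Let $\mathfrak k_z=L^2(\R^3;\C^4)$ if $|z|\le3L$, and $\mathfrak k_z=L^2(\Omega;\C^4)$ otherwise. Let $\Pi_z$ be the projection of $\mathfrak k=\bigoplus_z\mathfrak k_z$ onto $\mathfrak k_z$. A particle in $\mathfrak k$ thus has a site as well as a position. The map $Jf=(\chi_zf)_z$ is an isometry of $L^2(\Omega;\C^4)$ into $\mathfrak k$. Let $\cJ$ be the induced isometry of Fock spaces.

For $S\subset\R^3$ let $\fA(S)$ be the von Neumann algebra generated by the $a(f)$ with $f\in\mathfrak k_z$, $z\in S\cap I$. Its even elements commute with $\fA(S')$ when $S\cap S'=\emptyset$. Splitting $\mathfrak k$ into the range of $J$ and its complement factors the Fock space, in such a way that $a(Jf)=a(f)\otimes1$ and $\cJ\psi=\psi\otimes\mathrm{vacuum}$. Hence
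\begin{equation}\label{eq:algebras}
(X\otimes1)\cJ=\cJ X,\qquad\fF(B_r)\otimes1\subset\fA(B_{r+\eps}),\qquad\cJ^*\fA(B_r)\cJ\subset\fF(B_{r+\eps})
\end{equation}
for $r\le3L$. For the last inclusion, apply $a(f)\cJ=\cJ a(J^*f)$ to normal ordered monomials and take weak limits.

\subsection*{The kinetic energy}

Define the Hermitian matrix of vector fields $\cA_{zz'}=-i(\chi_{z'}\nabla\chi_z-\chi_z\nabla\chi_{z'})$. Since $\sum_z\chi_z\nabla\chi_z=0$ on $\Omega$, we have $(p-\cA)J=Jp$, and so $(p-\cA)^2J=J(-\Delta)$. Expanding the square,
\[
(p-\cA)^2=-\Delta+\sum_zv_z,\qquad v_z=-p\cdot\cA_z-\cA_z\cdot p+\tfrac12(\Pi_z\cA^2+\cA^2\Pi_z),
\]
where $\cA_z=\frac12(\Pi_z\cA+\cA\Pi_z)$. The coefficients of $v_z$ are supported in $B(z,\eps)$, and $|\partial^l\cA_z|\lesssim_l\eps^{-1-|l|}$. The operator $v_z$ involves only the sites in $I_z=I\cap B(z,4\eps)$. Let $\mathcal N_z$ be the number of particles with site in $I_z$, and let $\Theta_z=\one(\mathcal N_z\le n_0)$.

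\subsection*{The Coulomb energy}

Let $d\nu=r^{-5}dr\,dy$ on $\{r>\eps\}\times\R^3$. By \eqref{eq:FdlL},
\[
W=\sum_{z\in I}W_z+\int w_{r,y}\,d\nu-\mu_0N,\qquad\mu_0=\tfrac12\|g\|_2^2,
\]
where
\[
W_z=\sum_{i<j}e_ie_j\frac{\chi_z(x_i)^2+\chi_z(x_j)^2}2G_\eps(x_i-x_j),\qquad
w_{r,y}=\tfrac12Q(g_{r,y})^2-\tfrac12\one(r\le1)N(g_{r,y}^2).
\]
We detach the largest scales from the center. Fix $\eta\in C_c^\infty(B_2;[0,1])$ equal to one on $B_1$, and put
\[
g^\flat_{r,y}=\begin{cases}g_{r,y},&r\le\Lambda R,\\ \big(1-\eta(\cdot/a_r)\big)g_{r,y},&r>\Lambda R,\end{cases}
\qquad a_r=\begin{cases}4R,&r\le\Lambda^3R,\\4L,&r>\Lambda^3R.\end{cases}
\]
Define $w^\flat_{r,y}$ like $w_{r,y}$, with $g^\flat$ in place of $g$.

Suppose that a function $F$ of the configuration depends only on the particles in a set $S$. We let it act on the Fock space over $\mathfrak k$ by evaluating it on those particles whose site is at distance less than $\eps$ from $S$. Keeping the same symbol, we have $F\cJ=\cJ F$. We use $S=B(z,3\eps)$ for $W_z$, so that the relevant sites are those of $I_z$. For $w_{r,y}^\flat$ we use the support of $g_{r,y}^\flat$.

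\subsection*{The modified generator}

Call a site $z$ \textbf{inner} if $|z|\le2L$. Call $(r,y)$ inner if the support of $g^\flat_{r,y}$ meets $B_{2L}$. In that case $r\le\Lambda^3R$ and $|y|<2L+r$. We collect the other terms in
\[
H_0=\dG(-\Delta-\mu-\mu_0)+\sum_{z\text{ not inner}}\big(\dG(v_z)+W_z\big)+\int_{\text{not inner}}w^\flat_{r,y}\,d\nu .
\]
In each sector, $H_0$ is self-adjoint on the domain of $\dG(-\Delta)$. This domain contains the vectors $\cJ\psi_\alpha$. Moreover, $H_0$ is a sum of one-site Hamiltonians for $|z|\le L$ and of an \textbf{exterior Hamiltonian}, which involves only $I_{\rm ext}=\{z\in I:|z|>L\}$.

The inner terms are replaced by bounded ones. Let $v_z^K$ be $v_z$ with $p$ replaced by $p\one(|p|\le K)$. Let $W_z^M$ be $W_z$ without the pairs at distance at most $1/M$. Put
\begin{gather*}
h_z=\Theta_z\big(\dG(v_z^K)+W_z^M\big),\\
h_{r,y}=w_{r,y}^\flat\,\one\big(|w_{r,y}^\flat|\le\max(1,r)\max(R/r,\Lambda)^{1/10}\big),\\
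H_\eps=H_0+\sum_{z\text{ inner}}h_z+\int_{\text{inner}}h_{r,y}\,d\nu .
\end{gather*}
Note that $\Theta_z$ commutes with the operators that it multiplies.

We now define the damping. Let $P_z$ be the number of pairs of particles with sites in $I_z$ whose positions are at distance at most $1/M$. Let
\[
\gamma(p)=\eps^{-1}\min(|p|,K')\one(|p|>K/2)+R^{-10}.
\]
With a constant $C_*$ fixed in Lemma~\ref{lem:dom}, put
\[
D_z=C_*M\Theta_zP_z\quad(|z|\le2L),\qquad
D'_z=C_*n_0\one\big(\dG(\Pi_z)\le n_0\big)\dG(\gamma\Pi_z)\quad(|z|\le3L).
\]
Let $\mathcal D$ be this finite family of bounded nonnegative operators, and let $D$ be their sum. The damped evolution is $V_t=e^{-t(iH_\eps+D)}$. The $\eps$-modified system is the semigroup $\cT_t$ with generator
\begin{equation}\label{eq:lindblad}
\cL X=i[H_\eps,X]-DX-XD+2\sum_{A\in\mathcal D}A^{1/2}XA^{1/2}.
\end{equation}
It is defined by the Dyson series around $i[H_0,\cdot]$, with weak$^*$ integrals. The last term in \eqref{eq:lindblad} restores the normalization, so that $\cT_t1=1$. Expanding in that term alone shows that $X\mapsto\cT_tX-V_t^*XV_t$ is completely positive. In particular, $\cT_t$ is a contraction. It remains one if any of the $h_z$, $h_{r,y}$ or members of $\mathcal D$ are omitted.

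\section{Technical Estimates}

Let $q=p\one(K<|p|\le K')$, and let $W_z'$ be the part of $W_z$ coming from pairs at distance in $(1/K',1/M]$. The terms to be absorbed by the damping are
\[
H'=\sum_{z\text{ inner}}\Theta_z\big(W_z'-\dG(q\cdot\cA_z+\cA_z\cdot q)\big).
\]

\begin{lem}[Estimate for the Deleted Terms]\label{lem:dom}
If $C_*$ is a sufficiently large constant, then $\pm H'\le D$.
\end{lem}

\begin{proof}
Put $\kappa(p)=\min(|p|,K')^{1/2}$. For $f\in L^2(\R^3)$ write $f=f_1+f_2$ with $f_1=\one(|p|>K/2)f$.

Any entry $b$ of $\cA_z$ satisfies $\int|\hat b(k)|(1+\eps|k|)^ldk\lesssim_l\eps^{-1}$ for all $l$. We have $\kappa(p+k)\le\kappa(p)+|k|^{1/2}$, and $\kappa^2\ge1/\eps$ on the Fourier support of $f_1$. So Young's inequality gives $\|\kappa bf_1\|_2\lesssim\eps^{-1}\|\kappa f_1\|_2$. A momentum $|p|>K$ in $bf_2$ requires a momentum transfer $|k|\ge|p|/2$. Since $\eps K=R^{9/25}$, it follows that $\|\kappa\one(|p|>K)bf_2\|_2\lesssim R^{-20}\|f\|_2$. As $|q|\le\kappa^2\one(|p|>K)$, we obtain $|\langle qf',bf\rangle|\lesssim\|\gamma^{1/2}f'\|_2\|\gamma^{1/2}f\|_2$. Thus
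\begin{equation}\label{eq:kin}
\pm(q\cdot\cA_z+\cA_z\cdot q)\le C\sum_{z'\in I_z}\gamma\Pi_{z'} .
\end{equation}

Next we claim that, for $B=B(x_0,1/M)$,
\begin{equation}\label{eq:core}
\int_B\frac{\one(|x-x_0|>1/K')}{|x-x_0|}|f|^2dx\lesssim M\int_B|f|^2dx+\langle f,\gamma f\rangle .
\end{equation}
For $f_1$, use Kato's inequality on the momenta below $K'$, and bound the potential by $K'$ on the others. This contributes $C\|\kappa f_1\|_2^2$. For $f_2$, the rescaled Sobolev inequality on $B$ bounds the left side by a constant times
\[
M^{-2}\sup_B|f_2|^2\lesssim M\int_B|f_2|^2+M^{-19}\|\nabla^{10}f_2\|_2^2
\lesssim M\int_B|f|^2+M\|f_1\|_2^2+M\eps^{20}\|f\|_2^2 .
\]
The last two terms are $O(\langle f,\gamma f\rangle)$, because $M=K/\eps$ and $M\eps^{20}\le R^{-10}$. This proves \eqref{eq:core}.

Apply \eqref{eq:core} to one particle of each pair, with all sites and all other positions fixed. On the range of $\Theta_z$ each particle has fewer than $n_0$ partners, so
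\[
\Theta_z|W_z'|\le CM\Theta_zP_z+Cn_0\Theta_z\sum_{z'\in I_z}\dG(\gamma\Pi_{z'}).
\]
Finally, $\Theta_z\le\one(\dG(\Pi_{z'})\le n_0)$ for $z'\in I_z$, these projections commute with $\dG(\gamma\Pi_{z'})$, and each $z'$ belongs to boundedly many $I_z$. Together with \eqref{eq:kin}, this proves the lemma.
\end{proof}

\begin{lem}[Estimate for the Damping]\label{lem:cost}
We have $\|D^{1/2}\cJ\rho^{1/2}\|_{\HS}^2=o(1)$, uniformly in $K'$.
\end{lem}

\begin{proof}
On the range of $\cJ$, every particle is within $\eps$ of its site. Cover $B_{3L}$ by $O(L^3)$ balls of radius $1/2$. By \eqref{eq:pairs}, the operators $D_z$ contribute at most $CML^3M^{-3}=C\Lambda^6R^{-3/25}$.

The operators $D_z'$ contribute at most $C_*n_0\sum_{|z|\le3L}\int\langle\chi_zu_\xi,\gamma\chi_zu_\xi\rangle\,d\xi$. Consider the sites in one ball $B(y,1/2)$. For them we may replace $u_\xi$ by $f=\zeta u_\xi$, where the cutoff $\zeta$ equals one on $B(y,1)$. Write $f=f_1+f_2$ with $f_1=\one(|p|>K/4)f$, and use
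\[
\gamma\le2(\eps K)^{-1}p^2\one(|p|>K/2)+R^{-10}.
\]
As in the previous proof, $\|p\one(|p|>K/2)\chi_zf_2\|_2\lesssim R^{-20}\|f\|_2$. Moreover, for $s\ge1$,
\[
\sum_z\|\nabla(\chi_zf_1)\|_2^2\lesssim\|\nabla f_1\|_2^2+\eps^{-2}\|f_1\|_2^2\lesssim K^{2-2s}\|f\|_{H^s}^2 .
\]
Take $s=49/20$ and apply \eqref{eq:Hs}. The total is at most $Cn_0L^3(\eps^{-1}K^{-39/10}+R^{-10})$. By \eqref{eq:param}, this is $O(\Lambda^6R^{-0.134})$.
\end{proof}

\begin{lem}[Estimate for the Remainder]\label{lem:error}
Let $\mathcal E=\cJ H-(H_\eps+H')\cJ$. If $K'$ is sufficiently large, then $\|\mathcal E\rho^{1/2}\|_{\HS}\lesssim\Lambda^{-1/2}+o(1)$.
\end{lem}

\begin{proof}
The operator $\mathcal E$ has four parts.

\emph{Momenta above $K'$ and distances below $1/K'$.} There are finitely many inner sites. By \eqref{eq:Hs} with $s=1$, \eqref{eq:pairs} with $\phi=|x|^{-2}$, and dominated convergence, this part tends to zero as $K'\to\infty$. We fix $K'$ so that it is at most $1/R$.

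\emph{Crowded cells.} These give $(1-\Theta_z)(\dG(v_z)+W_z)\cJ$ for inner $z$. We have $1-\Theta_z\le(\mathcal N_z/n_0)^k$ and $\dG(v_z)^2\le\mathcal N_z\dG(v_z^2)$ as forms. On the range of $\cJ$ we have $\mathcal N_z\le N_z$, where $N_z$ counts the particles in $B(z,1)$. So the squared norm of this operator on $\rho^{1/2}$ is at most a constant times
\[
n_0^{-k}\int(1+N_z)^{k+1}\|v_zJu_\xi\|^2d\xi+n_0^{-k}\omega\Big(N_z^{k+2}\sum_{i\ne j:\ x_i,x_j\in B(z,1)}|x_i-x_j|^{-2}\Big)\lesssim_kn_0^{-k}\eps^{-4}.
\]
There are $O((L/\eps)^3)$ inner sites, so the total is $o(1)$ for large $k$.

\emph{Large fluctuations.} These give $\cJ\int_{\rm inner}(w^\flat_{r,y}-h_{r,y})\,d\nu$. By \eqref{eq:Q},
\begin{equation}\label{eq:Qg}
\|Q(g_{r,y})\|_{\omega,k}\lesssim_kr^{1/2}\quad(r\ge1),\qquad
\|Q(g_{r,y}-g_{r,y}^\flat)\|_{\omega,k}\lesssim_ka_r^{1/2}\le r^{1/2}\quad(r>\Lambda R).
\end{equation}
Together with \eqref{eq:N}, this gives $\|w_{r,y}^\flat\|_{\omega,k}\lesssim_k\max(1,r)$ for all $k$. By Chebyshev's inequality,
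\[
\|w_{r,y}^\flat-h_{r,y}\|_{\omega,2}\lesssim\max(1,r)\max(R/r,\Lambda)^{-20}.
\]
The range $r\le1$ contributes $O(L^3\eps^{-4}R^{-20})=o(1)$. The range $r>1$ contributes at most
\[
C\int_1^{\Lambda^3R}r^{-4}(L+r)^3\max(R/r,\Lambda)^{-20}dr\lesssim\Lambda^{-11}.
\]

\emph{The far field.} This gives $\cJ\int_{r>\Lambda R}(w_{r,y}-w^\flat_{r,y})\,d\nu$. The integrand vanishes unless $|y|\le3r$. By \eqref{eq:Qg}, its norm $\|\cdot\|_{\omega,2}$ is $O((a_rr)^{1/2})$. The contribution is therefore at most
\[
C\int_{\Lambda R}^\infty a_r^{1/2}r^{-3/2}dr\lesssim\Big(\frac R{\Lambda R}\Big)^{1/2}+\Big(\frac L{\Lambda^3R}\Big)^{1/2}=2\Lambda^{-1/2}.\qedhere
\]
\end{proof}

\section{Accuracy of the $\eps$-Modified System}

\begin{proof}[Proof of Theorem \ref{thm:eps}, estimate \eqref{eq:accuracy}]
Let $a=\|D^{1/2}\cJ\rho^{1/2}\|_{\HS}$ and $a'=\|\mathcal E\rho^{1/2}\|_{\HS}$. Put
\[
\Psi_t=\cJ e^{-itH}\rho^{1/2}=\cJ\rho^{1/2}e^{-itH},\qquad Z_t=V_t\Psi_0-\Psi_t .
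\]
On each eigenvector $\psi_\alpha$ we have
\[
\partial_tZ_t=-(iH_\eps+D)Z_t+(iH'-D)\Psi_t+i\mathcal E\rho^{1/2}e^{-itH}.
\]
By Lemma~\ref{lem:dom}, $|\langle\phi,H'\phi'\rangle|\le\|D^{1/2}\phi\|\|D^{1/2}\phi'\|$ for all vectors $\phi,\phi'$. Summing over $\alpha$, we find, in the integrated sense,
\[
\frac12\frac d{dt}\|Z_t\|_{\HS}^2\le-\|D^{1/2}Z_t\|_{\HS}^2+2a\|D^{1/2}Z_t\|_{\HS}+a'\|Z_t\|_{\HS}\le a^2+a'\|Z_t\|_{\HS}.
\]
This is where the dissipation is used: the estimate needs no bound on the modified solution. It follows that $\|Z_t\|_{\HS}\le\delta:=a\sqrt{2t}+a't$.

Let $\|b\|\le1$. By \eqref{eq:algebras},
\[
\langle\rho^{1/2},\tau_t(X)\rho^{1/2}b\rangle_{\HS}=\langle\Psi_t,(X\otimes1)\Psi_tb\rangle_{\HS}.
\]
This differs from $\langle V_t\Psi_0,(X\otimes1)V_t\Psi_0b\rangle_{\HS}$ by at most $2\delta$. The map $\mathcal S=\cT_t-V_t^*(\cdot)V_t$ is completely positive, and $\mathcal S(1)=1-V_t^*V_t$. Its Stinespring representation therefore gives
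\[
|\langle\Psi_0,\mathcal S(X\otimes1)\Psi_0b\rangle_{\HS}|\le\langle\Psi_0,\mathcal S(1)\Psi_0\rangle_{\HS}=1-\|V_t\Psi_0\|_{\HS}^2\le2\delta .
\]
Hence $\|\tau_t(X)-X^\eps(t)\|_\rho\le4\delta$. Now apply Lemmas~\ref{lem:cost} and \ref{lem:error}, and take $R_0(\Lambda)$ so large that the terms $o(1)$ contribute at most $\Lambda^{-100}$.
\end{proof}

\section{Locality of the $\eps$-Modified System}

Call $h_{r,y}$ \textbf{long} if $r>R/\Lambda$. Let $\cT^0_t$ be the semigroup obtained by omitting the long terms.

\begin{lem}[A Light Cone Without the Long Terms]\label{lem:LR}
Let $\Lambda\ge\Lambda_*$, $0\le t\le1$ and $\ell+R\le L$. Then every $X\in\fA(B_\ell)$ satisfies
\[
\dist\big(\cT_t^0X,\fA(B_{\ell+R})\big)\le e^{-(\log\Lambda)^2/2}\|X\| .
\]
\end{lem}

\begin{proof}
\emph{The terms.} Apart from the one-site operators (which include the $D'_z$) and the exterior Hamiltonian, the generator of $\cT^0$ is a finite sum of bounded Lindblad generators $\cL_j$, which we call terms. Each has a scale $r_j$, and a support $S_j$ consisting of the sites it involves. For each inner $z$ there is one term of scale $\eps$, formed from $h_z$ and $D_z$. The other terms have scales $r_j\in2^{\mathbb N_0}\eps$ with $r_j\le R/\Lambda$. They collect those $h_{r,y}$, not long, for which $r_j\le r<2r_j$ and $y$ lies in a lattice cube of side $r_j$.

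With $\vartheta=1/80$ we have
\begin{equation}\label{eq:terms}
\operatorname{diam}S_j\le8r_j,\qquad\|\cL_j\|\lesssim(R/r_j)^{1-\vartheta}.
\end{equation}
Indeed, a term of the first kind has norm $O(n_0^2M)$, and $n_0^2M=R^{79/50}=(R/\eps)^{1-\vartheta}$. A term of the second kind has norm at most $C\max(1,1/r_j)(R/r_j)^{1/10}\lesssim(R/r_j)^{3/5}$. Also, a ball of radius $r'\ge r$ meets the supports of $O((r'/r)^3)$ terms of scale $r$.

For $S\subset I$ let $S^{+d}$ be the set of sites at distance at most $d$ from $S$, and let
\[
[X]_S=\dist(X,\fA(I\setminus S)).
\]
This seminorm increases with $S$. Since $\cL_j$ is built from even elements of $\fA(S_j)$, it annihilates $\fA(I\setminus S_j)$. Therefore $\|\cL_jX\|\le\|\cL_j\|\,[X]_{S_j}$.

\emph{The levels.} Define $\Lambda_k$, $k\ge0$, by $\Lambda_1=R/\eps$ and $\Lambda_{k+1}=\Lambda_k^{1-\vartheta/8}$. Let $k_*$ be the last index with $\Lambda_{k_*}\ge\Lambda$. A term has level $k\in\{1,\dots,k_*\}$ if $R/\Lambda_k\le r_j<R/\Lambda_{k+1}$. We regard the exterior Hamiltonian as a term of level $\infty$ with support $I_{\rm ext}$. Put $c_k=R\Lambda_k^{-\vartheta/4}$, $\delta_k=e^{-(\log\Lambda_k)^2/2}$ and $d_0=0$. For $1\le k\le k_*$ put
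\[
b_k=8R/\Lambda_{k+1},\qquad q_k=\lceil(\log\Lambda_k)^2\rceil,\qquad d_k=6(q_k+2)b_k,\qquad t_k=b_k/c_{k-1}.
\]
If $\Lambda_*$ is large, then
\begin{equation}\label{eq:scales}
d_{k-1}\le b_k,\qquad d_k/t_k\le c_k,\qquad\Lambda_k^{-1}\le t_k\le1,\qquad d_k+c_k\le R .
\end{equation}
The terms of level $k$ have diameter at most $b_k$. By \eqref{eq:terms}, the sum of their norms is $O(\Lambda^6\Lambda_k^4)=O(\Lambda_k^{10})$. For those among them which meet a given ball of radius $3b_k$,
\begin{equation}\label{eq:half}
t_k\sum\|\cL_j\|\le Ct_k\Lambda_k^{3\vartheta/8}\Lambda_k^{1-\vartheta}=8C\Lambda_k^{-\vartheta/2}\Lambda_{k-1}^{\vartheta/4}\le\tfrac12 .
\end{equation}

\emph{The induction.} We prove the following claim for $0\le k\le k_*$. Let $\mathcal P_t$ be obtained from $\cT_t^0$ by omitting any set of terms of finite level. Let $0\le t\le1$, $d\ge d_k+c_kt$ and $S\subset I$. Suppose that the support of each term of $\mathcal P$ of level above $k$ is contained in $S$ or disjoint from $S^{+d}$. Then, for all $X$,
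\begin{equation}\label{eq:claim}
[\mathcal P_tX]_S\le[X]_{S^{+d}}+\delta_k\|X\| .
\end{equation}
For $k=0$, no term couples $S$ to its complement. So $\mathcal P_t$ is a contraction which preserves $\fA(I\setminus S)$, and the claim holds.

Assume the claim for $k-1$. We first treat one time step. Suppose that the hypothesis on supports holds with $d=d_k$. Let $X\in\fA(I\setminus S^{+d_k})$ have norm one, and for $Y\subset I$ put $F(Y)=\sup_{s\le t_k}[\mathcal P_sX]_Y\le1$.

Call $Y$ \emph{allowed} if $Y^{+2b_k}\subset S^{+d_k}$, and if either $Y\supset S$ or $Y^{+2b_k}\cap S=\emptyset$. For an allowed $Y$, let $\mathcal C(Y)$ be the set of terms of $\mathcal P$ of level $k$ which meet $Y^{+2b_k}$ and are not contained in $Y$. Let $\mathcal P'$ be $\mathcal P$ without these terms. The claim for $k-1$ applies to $\mathcal P'$ and $Y$ with $d=2b_k$, for times $s\le t_k$. It gives $[\mathcal P'_sX]_Y\le\delta_{k-1}$. Duhamel's formula
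\[
\mathcal P_sX=\mathcal P'_sX+\sum_{j\in\mathcal C(Y)}\int_0^s\mathcal P'_{s-s'}\cL_j\mathcal P_{s'}X\,ds'
\]
then yields
\begin{equation}\label{eq:recursion}
F(Y)\le\delta_{k-1}+t_k\sum_{j\in\mathcal C(Y)}\|\cL_j\|F(S_j).
\end{equation}

Start from the allowed set $Y_0=S^{+d_k/2}$. Every site of a term in $\mathcal C(Y_0)$ has distance from $S$ within $3b_k$ of $d_k/2$. Each further use of \eqref{eq:recursion} increases this margin by at most $3b_k$. Since $d_k/2=3(q_k+2)b_k$, the sets to which we apply \eqref{eq:recursion} in the next $q_k$ iterations are all allowed, and \eqref{eq:half} holds for each of them. Hence $F(S_j)\le2\delta_{k-1}+2^{-q_k}$ for $j\in\mathcal C(Y_0)$, and
\[
F(S)\le F(Y_0)\le\delta':=C\Lambda_k^{10}(\delta_{k-1}+2^{-q_k}).
\]

A general $X$ is the sum of an element of $\fA(I\setminus S^{+d_k})$ of norm at most $2\|X\|$ and an operator of norm $[X]_{S^{+d_k}}$. Thus $[\mathcal P_sX]_S\le[X]_{S^{+d_k}}+2\delta'\|X\|$ for $s\le t_k$. Now let $t$ and $d$ be as in the claim, and apply this $\lceil t/t_k\rceil\le2\Lambda_k$ times, enlarging the set by $d_k$ each time. By \eqref{eq:scales}, the total enlargement is at most $d_k+c_kt\le d$. So the hypothesis on supports holds at each step. The total error is at most $4\Lambda_k\delta'\|X\|$. This is at most $\delta_k\|X\|$ for large $\Lambda_*$, because $\log\Lambda_{k-1}=(1-\vartheta/8)^{-1}\log\Lambda_k$ and $\log2>1/2$. The claim follows.

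To finish, apply \eqref{eq:claim} with $k=k_*$, $d=R$ and $S=I\setminus B_{\ell+R}\supset I_{\rm ext}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eps}, estimate \eqref{eq:locality}]
Let $\cL'$ be the part of the generator formed by the long terms. Its norm is bounded independently of $R$:
\[
\|\cL'\|\lesssim\int_{R/\Lambda}^{\Lambda^3R}r^{-4}\Lambda^{1/10}(L+r)^3dr\lesssim\Lambda^{10}.
\]
Two applications of Duhamel's formula give, in norm,
\[
\cT_t=\cT_t^0+\int_0^t\cT_{t-s}^0\cL'\cT_s^0\,ds+O(t^2\Lambda^{20}).
\]
Let $\delta=e^{-(\log\Lambda)^2/2}$. We have $X\otimes1\in\fA(B_{2R})$, so by Lemma~\ref{lem:LR} the operator $\cT_s^0(X\otimes1)$ is within $\delta$ of $\fA(B_{3R})$.

If $r>\Lambda R$, then $g^\flat_{r,y}$ vanishes on $B_{4R}$, and $h_{r,y}$ commutes with $\fA(B_{3R})$. The other long terms have supports of diameter at most $2\Lambda R+2\eps$. Therefore $\cL'$ maps $\fA(B_{3R})$ into $\fA(B_{3\Lambda R})$. By Lemma~\ref{lem:LR} again, the integrand applied to $X\otimes1$ is within $O(\Lambda^{10}\delta)$ of $\fA(B_L)$. The same holds for the integral, since $\fA(B_L)$ is weak$^*$ closed. As $\Lambda^{10}\delta\lesssim\Lambda^{-100}$, the estimate follows from \eqref{eq:algebras}.
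\end{proof}

\section{Proof of the Main Result}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Complex conjugation reverses time and preserves $\rho$ and the local algebras, so we may assume that $t>0$. Let $k$ be a large integer, $s=t/k$ and $\Lambda=s^{-1/40}$. Increase $R$ so that $R\ge R_0(\Lambda)$, and put $R_l=(2\Lambda^2)^lR$ and $R'=2R_k$.

At time $s$, the right sides of \eqref{eq:accuracy} and \eqref{eq:locality} are $O(s^{81/80})$. Since $X^\eps(s)$ is a contraction, a local approximant of it can be rescaled to a contraction, at the cost of doubling the error. Starting from $X_0=X$, Theorem~\ref{thm:eps} therefore provides contractions $X_l\in\fF(B_{R_l})$, $1\le l\le k$, with $\|\tau_s(X_{l-1})-X_l\|_\rho\lesssim s^{81/80}$. The norm $\|\cdot\|_\rho$ is invariant under $\tau$, so
\[
\|\tau_t(X)-X_k\|_\rho\lesssim k(t/k)^{81/80}.
\]
The right side tends to zero as $k\to\infty$.
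\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We write $\omega_n,\rho_n,\tau^n$ for the objects belonging to $\Omega_n$. When a ball is fixed, we discard the finitely many $n$ for which $\Omega_n$ does not contain its $3$-neighborhood.

\emph{Step 1: compactness.} Let $\Delta^{\rm N}$ be the Neumann Laplacian of $B_R$. The operator $\dG(1-\Delta^{\rm N})$ has compact resolvent on $\mathcal F_{B_R}$. By Lemma~\ref{lem:density}, its expectation in $\omega_n$ is bounded in $n$. So for each $\delta>0$ there is a finite rank projection $P\in\mathcal B(\mathcal F_{B_R})$ with
\begin{equation}\label{eq:tight}
\sup_n\omega_n(1-P)\le\delta^2 .
\end{equation}
The restrictions of the $\omega_n$ to $\fF(B_R)$ are thus relatively compact in norm. A diagonal argument proves the first assertion.

\emph{Step 2: the limit dynamics on a larger algebra.} Call a bounded sequence $x_n\in\mathcal B(\mathcal F_{\Omega_n})$ \emph{regular} if, for every $\delta>0$, there is a bounded sequence $b_n$ with
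\[
\sup_n\|x_n\rho_n^{1/2}-\rho_n^{1/2}b_n\|_{\HS}\le\delta ,
\]
and if the same holds for $x_n^*$. Regular sequences form a $*$-algebra, which is invariant under $(\tau^n_t)_n$. They belong to the set $\mathcal N$ of Lemma~\ref{lem:ultra}, because $\|z_nx_n\rho_n^{1/2}\|_{\HS}\le\delta\|z_n\|+\|b_n\|\|z_n\rho_n^{1/2}\|_{\HS}$. For a regular sequence and any operators $Y_n$ we also have
\begin{equation}\label{eq:regular}
|\omega_n(Y_nx_n)|\le\delta\|Y_n\|+C_\delta\|Y_n\|_{\rho_n}.
\end{equation}

We claim that constant local sequences are regular. Let $f\in C_c^\infty(B(y,1);\C^4)$, and let $A$ be $a(f)$ or $a^*(f)$. Up to a sign, $[H,A]$ annihilates or creates a particle with wave function $(-\Delta-\mu+e\Phi)f$, where $\Phi$ is the potential of the other particles. Only particles in $B(y,1)$ contribute to the sums which define these operators. So the Cauchy--Schwarz inequality and \eqref{eq:N} give
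\[
\|[H,A]\rho_n^{1/2}\|_{\HS}^2\lesssim_f\omega_n\big((1+N_y)(1+\|\Phi\|_{L^2(B(y,1))}^2)\big)\lesssim1 .
\]
Hence $\|(\tau_t^n(A)-A)\rho_n^{1/2}\|_{\HS}\lesssim_f|t|$. The average $A_s=(\pi s)^{-1/2}\int e^{-t^2/s}\tau^n_t(A)\,dt$ satisfies $A_s\rho_n^{1/2}=\rho_n^{1/2}b_n$ with $\|b_n\|\le e^{\beta^2/4s}\|A\|$, by a shift of the contour. Letting $s$ be small, we see that $A$ is regular.

It follows that polynomials in such operators are regular. By Kaplansky's theorem, each $X\in\fF(B_R)$ is a bounded $*$-strong limit of such polynomials. By \eqref{eq:tight}, the convergence on $\rho_n^{1/2}$ is uniform in $n$. This proves the claim.

Fix a free ultrafilter $\mathcal U$, and apply Lemma~\ref{lem:ultra} to the states $\omega_n$ of $\mathcal B(\mathcal F_{\Omega_n})$. Their modular groups are $s\mapsto\tau^n_{-\beta s}$. So $\widetilde\sigma_t=(\tau_t^n)_n$ is a $\sigma$-weakly continuous automorphism group of $\widetilde\fM$, for which $\widetilde\omega$ is $\beta$-KMS. Let $\fM_0\subset\widetilde\fM$ be the von Neumann algebra generated by the constant local sequences. The state $\widetilde\omega$ is faithful and normal on $\fM_0$, and it extends $\omega_\infty$. Its GNS representation therefore identifies $\fM_0$ with $\fM$, and $\widetilde\omega$ with the state defined by $\Psi$.

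\emph{Step 3: invariance of $\fM_0$.} Let $X$ be a local contraction and $t\in\R$. For each $k\ge1$, Theorem~\ref{thm:local} gives a radius $R_k$ and contractions $X_{k,n}\in\fF(B_{R_k})$ with $\|\tau_t^n(X)-X_{k,n}\|_{\rho_n}\le1/k$ for large $n$. Let $X_k\in\fF(B_{R_k})$ be the weak limit of $X_{k,n}$ along $\mathcal U$. Take $P$ as in \eqref{eq:tight} for the ball $B_{R_k}$. Then $P(X_{k,n}-X_k)P\to0$ in norm along $\mathcal U$, while $\|Y-PYP\|_{\rho_n}\le2\delta\|Y\|$ for every $Y$. Hence
\[
\lim_{\mathcal U}\|\tau_t^n(X)-X_k\|_{\rho_n}\le1/k .
\]
Let $X_\infty\in\fM_0$ be a weak cluster point of the $X_k$, and put $Y=\widetilde\sigma_t(X)-X_\infty$. By \eqref{eq:regular}, $\widetilde\omega(Yx)=0$ for every regular $x$. Take $x=\widetilde\sigma_t(X)^*$ and $x=X_k^*$, and pass to the cluster point. This gives $\widetilde\omega(YY^*)=0$, so $Y=0$. Thus $\widetilde\sigma_t(\fM_0)\subset\fM_0$ for all $t\in\R$.

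\emph{Step 4: convergence.} By Step 3, $\widetilde\sigma$ restricts to an automorphism group $\sigma$ of $\fM$, for which the faithful state defined by $\Psi$ is $\beta$-KMS. By Takesaki's theorem, $\sigma$ is determined by $\omega_\infty$. In particular it does not depend on $\mathcal U$. By construction, \eqref{eq:green} holds with the limit taken along $\mathcal U$. Since $\mathcal U$ was arbitrary, it holds as an ordinary limit.
\end{proof}

\chapter{Open Problems}\label{ch:open}

\section{Unequal Masses}

The most natural next case is that of electrons and nuclei. Apart from the Gibbs property, the only information about the state used in Chapter~\ref{ch:eps} is Theorem~\ref{thm:bounds}, which we derived from Lemma~\ref{lem:FP}. Without charge symmetry, the two path measures in the proof of that lemma differ, and their product is no longer a square. It is not clear that \eqref{eq:Q} remains true uniformly in space, since an interface between two phases could carry a dipole layer. One may have to control the time increments of the charge fluctuations instead of their size.

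\section{Rates, Other States and the Radiation Field}

The radius $R'$ in Theorem~\ref{thm:local} grows extremely fast with $t$ and $1/\delta$, and we do not know the true shape of the region of influence. Our estimates also use the time invariance of the Gibbs state, and they are not uniform as $\beta\to\infty$. They say nothing about ground states, or about states which are out of equilibrium everywhere. Finally, one can couple the spins to a dynamical magnetic field, as in \cite{Kie20}. Stability then holds only for a small fine structure constant \cite{LS10}. Whether the infinite system has a time evolution throughout the stable range is open.

\end{document}
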